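\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\hat{h}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Dynamical Wieferich primes]{On dynamical Wieferich primes for families of polynomials}
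\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial of degree at least $2$ over the function field $K$ of a curve over $\Qbar$. Let $a\in K$, and let $b\in K$ be preperiodic but not postcritical. We prove that the multiple zeros of all nonzero terms of the sequence $f^n(a)-b$ lie in one finite set of places. This is a dynamical counterpart of the theorem of Ulmer--Urz\'ua and Corvaja--Demeio--Masser--Zannier on tangencies between the zero section of an elliptic surface and the multiples of another section. No assumption is made on the bifurcations of the family. It follows that for large $n$ every primitive prime divisor of $f^n(a)-b$ is simple, where Gratton--Nguyen--Tucker had found one such divisor. We also treat a large class of wandering targets $b$. The proof combines arithmetic equidistribution with a comparison between the speeds at which the marked point and the critical points move.
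\end{abstract}
\maketitle

\section{Introduction}

A Wieferich prime is a prime whose square divides the first term of the sequence $2^n-1$ in which it occurs. Over a function field of characteristic zero, a repeated factor of this kind is a tangency between two curves on a surface, and so an unlikely intersection. For the multiplicative group, differentiation shows that there are only finitely many. For elliptic surfaces, Ulmer and Urz\'ua \cite[Theorem 1.1]{UU} and Corvaja, Demeio, Masser and Zannier \cite{CDMZ} proved that the multiples of a non-torsion section are tangent to the zero section above only finitely many points of the base. The purpose of this article is to prove the same for the iterates of a polynomial.

The main results are Theorems \ref{main} and \ref{wandering}. Here is a concrete case. Let $f(z)=z^3+z^2+tz$ and let $a\in\Qbar[t]$ be arbitrary. Then there is a nonzero $R\in\Qbar[t]$ which vanishes at every multiple root of every nonzero polynomial $f^n(a)$. The general problem is the following.

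\begin{question}\label{question}
Let $f$ be a rational map of degree $d\ge2$ over the function field of a curve in characteristic zero, and let $a,b$ be points such that $b$ is not postcritical. Are there only finitely many places at which some nonzero term $f^n(a)-b$ has a multiple zero?
\end{question}

Some condition on $b$ is needed: if $b=f^l(c)$ with $c$ critical and $l\ge1$, then the zeros of $f^j(a)-c$ give multiple zeros of $f^{j+l}(a)-b$.

Ingram and Silverman \cite{IS} studied the primitive divisors of these sequences over number fields, for preperiodic $b$. Over function fields, Gratton, Nguyen and Tucker \cite{GNT} used the $abc$ theorem to find, under natural hypotheses, a simple primitive divisor in all but finitely many terms; see also \cite{GhNT}. That method leaves room for $o(d^n)$ multiple zeros in the $n$-th term. Exact transversality is known for critical orbits in special families, for instance by the integrality arguments of Gleason and Epstein \cite{Ep}. For an arbitrary active marked point, De Th\'elin, Gauthier and Vigny \cite{DGV} and Ji and Xie \cite{JX} obtain transversality almost everywhere for the bifurcation measure, but this gives no information on a countable set of parameters.

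\subsection{Setup}
Let $B$ be a smooth irreducible curve over $\Qbar$, let $K=\Qbar(B)$, and let $f\in K[z]$ have degree $d\ge2$. We view $f$ as a family of polynomials $f_t$ and call the elements of $K$ \emph{marked points}. For $a\in K$ we write $a_n=f^n(a)$. A marked point is \emph{postcritical} if it equals $f^l(c)$ for some $l\ge1$ and some zero $c\in\overline K$ of $f'$.

\begin{definition}
A place $t$ of $K$ is a \emph{Wieferich prime} for $(f,a,b)$ if $2\le\ord_t(a_n-b)<\infty$ for some $n\ge0$.
\end{definition}

Given an embedding $\Qbar\subset\C$, the point $a$ is \emph{passive} at $t\in B(\C)$ if $(a_n)_n$ is a normal family near $t$, and \emph{active} otherwise. Here we consider only parameters at which $f_t$ is a polynomial of degree $d$.

\subsection{Finiteness of Wieferich primes}
Our first result answers Question \ref{question} for all polynomials over $K$ and all preperiodic targets.

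\begin{theorem}\label{main}
Let $f\in K[z]$ have degree at least $2$ and let $a,b\in K$. If $b$ is preperiodic and not postcritical, then $(f,a,b)$ has only finitely many Wieferich primes.
\end{theorem}

A zero of $a_n-b$ is \emph{primitive} if it is not a zero of an earlier term. A place is primitive for at most one $n$, so we get the following.

\begin{corollary}
In the situation of Theorem \ref{main}, for all large $n$ with $a_n\ne b$, every primitive zero of $a_n-b$ is simple.
\end{corollary}

\subsection{Wandering targets}
When $b$ has infinite orbit, we need to know its behavior at one active parameter.

\begin{theorem}\label{wandering}
Let $a,b\in K$, with $b$ neither preperiodic nor postcritical. Suppose that for some embedding $\Qbar\subset\C$ there is a parameter $t_1$ at which $a$ is active and $b(t_1)$ is attracted to $\infty$ or to an attracting cycle. Then $(f,a,b)$ has only finitely many Wieferich primes.
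\end{theorem}

For integral families this hypothesis fails only in a very special situation.

\begin{corollary}\label{integral}
Let $f\in\overline{\Z}[t][z]$ be monic, and let $a,b\in\overline{\Z}[t]$ with $b$ not postcritical. Assume that $\deg a_n\to\infty$ and that $a_n$ is monic for large $n$. If $(f,a,b)$ has infinitely many Wieferich primes, then $b$ is not preperiodic, and yet $b(t)$ is preperiodic whenever $a(t)$ is.
\end{corollary}

By Baker and DeMarco \cite{BD}, the last property forces a dynamical relation between $a$ and $b$. We do not settle Question \ref{question} in full. Non-polynomial maps, the remaining wandering targets, and constant fields larger than $\Qbar$ are not treated here.

\subsection{Outline of the argument}
Suppose that there are infinitely many Wieferich primes. They form a Galois stable set, so it suffices to prove transversality at one conjugate. We choose a conjugate $t_0$ at which the derivative grows along the orbit of $a(t_0)$, except at a few very close approaches to critical points. Height inequalities do not exclude these approaches, and a single one can cancel all the expansion gained before it. This is the main difficulty.

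We therefore work with degrees. On a nested sequence of discs about $t_0$ we compare the degree of $t\mapsto a_N(t)$ with that of $z\mapsto f_{t_0}^N(z)$, as one does with parapuzzles \cite{Ly}. The ratio cannot increase as long as the critical values move much more slowly than $a_N$. To obtain this slowness, we localize so that each critical point is either passive, or active wherever $a$ is. We then bound the escape rate of a critical point in terms of that of $a$, by a variant of the box argument of Bass and Burdzy \cite{BB}. Below the last scale reached by the orbit, a critical value that catches up with $a_n$ would make the Julia set too large near the target.

\subsection{Organization}
In \S\ref{prelim} we make some reductions and choose a parameter disc. In \S\ref{galois} we select the conjugates. The nested discs are constructed in \S\ref{degrees}, and the proofs are completed in \S\ref{target}.

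\section{Preliminaries}\label{prelim}

We may replace $K$ by a finite extension, conjugate $f$ by an affine map, and discard finitely many places. So we assume that $B$ is an affine curve over a number field $F\subset\C$, that $f$ is monic, and that the coefficients of $f$, its critical points, $a$ and $b$ belong to $F[B]$. We write $\overline B$ for the smooth completion of $B$, and $\Delta(z,r)$ for an open disc. For standard facts in complex dynamics see \cite{CG,Mi}.

\subsection{Escape rates and heights}
The function $G(t,z)=\lim d^{-n}\log^+|f_t^n(z)|$ is plurisubharmonic and locally H\"older continuous in $(t,z)$. For a marked point $x$, put $G_x(t)=G(t,x(t))$. The activity locus of $x$ is
\[
\partial\{G_x=0\}=\operatorname{supp}dd^cG_x .
\]
It has no isolated points. We denote the activity locus of $a$ by $\Sigma$.

The canonical height $\hh_f(x)$ over $K$ vanishes only if $x$ is preperiodic or the pair $(f,x)$ is conjugate to a pair defined over $\Qbar$ \cite{DeM}. If $\hh_f(a)=0$, then Theorem \ref{main} is trivial and Theorem \ref{wandering} is vacuous. So we assume $\hh_f(a)>0$. We use the following case of \cite[Theorem 6.2.3]{YZ}; see also \cite{FG}.

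\begin{theorem}[Equidistribution]\label{equi}
Suppose that $\hh_f(x)>0$, and let $t_i\in B(\Qbar)$ be distinct points with $\hh_{f_{t_i}}(x(t_i))\to0$. Then their $\Gal(\Qbar/F)$-orbits equidistribute in $B(\C)$ with respect to a probability measure $\mu_x$ proportional to $dd^cG_x$.
\end{theorem}

Let $h$ denote the Weil height, and also a height of degree one on $\overline B$. By \cite{CS} we have $|\hh_{f_t}-h|\le C(1+h(t))$, and $\hh_{f_t}(a(t))/h(t)\to\hh_f(a)$ as $h(t)\to\infty$. Hence, if $a_n(t)=b(t)$ and $n$ is large,
\begin{equation}\label{heights}
h(t)\le C,\qquad \hh_{f_t}(a_l(t))\le Cd^{\,l-n}\quad(0\le l\le n).
\end{equation}

\begin{lemma}\label{reduction}
If Theorem \ref{main} or Theorem \ref{wandering} fails, then it fails for a triple with the following properties. The point $b$ is not periodic, and there is a sequence of distinct $t\in B(\Qbar)$, with integers $n=n(t)\to\infty$, such that $2\le\ord_t(a_n-b)<\infty$ and none of $a_0(t),\dots,a_{n-1}(t)$ is critical for $f_t$.
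\end{lemma}

\begin{proof}
Suppose that $b$ belongs to a cycle $Z$. No point of $f^{-1}(Z)$ is critical or postcritical. Discard the places at which two of these points meet, or one of them meets $a$ or a critical point. At any other Wieferich prime, the orbit of $a$ enters $Z$ through some $b'\in f^{-1}(Z)\setminus Z$, with the same order of contact. So we may replace $b$ by one of these points $b'$.

Each nonzero $a_n-b$ has finitely many zeros, so $n\to\infty$. Suppose that the orbit meets a critical point before time $n$ for infinitely many $t$. Let $a_j(t)=c(t)$ be the last such meeting; we may assume that $c$ is independent of $t$. Put $v=f(c)$. Then $\ord_t(a_{j+1}-v)\ge2$, so $t$ is a multiple zero of $f^{n-j-1}(v)-b$. This function is nonzero because $b$ is not postcritical. It follows that $n-j\to\infty$ and that $v$ is not preperiodic.

If $(f,v)$ were constant in some coordinate, then $b$ would be non-constant in that coordinate and $db$ would have infinitely many zeros. So $\hh_f(v)>0$. By \eqref{heights} and Theorem \ref{equi}, applied to both $a$ and $v$, these points have the same activity locus. We replace $a$ by $v$.
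\end{proof}

From now on we assume that we have such a sequence, and we translate so that $b=0$.

\subsection{Robust parameters}
Call $t_*$ \emph{robust} if every indifferent cycle of $f_{t_*}$ continues holomorphically to nearby parameters with the same multiplier and, in the parabolic case, the same number of petals.

If $t_*$ is robust and $z$ is in the Fatou set of $f_{t_*}$, then the maps $(t,z')\mapsto f_t^n(z')$ form a normal family near $(t_*,z)$. For attracting and parabolic basins this is clear. The multiplier of a Siegel cycle is constant along a curve defined over $\Qbar$. It is therefore algebraic, and so Diophantine by Baker's theorem on linear forms in logarithms. The perturbative form of Siegel's theorem (see the proof in \cite[\S II.6]{CG}) then shows that compact subsets of the Siegel disc remain in the Siegel disc of $f_t$.

The next lemma is a weak form of the similarity between parameter and phase space \cite{Tan}.

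\begin{lemma}\label{similarity}
Let $x$ be a marked point. Let $\tau_i$ be non-constant holomorphic maps from a disc to $B(\C)$ which converge to the constant $t_*$, and suppose that $f^{n_i}(x)\circ\tau_i$ converges to a non-constant function $\Psi$. Let $J$ be the Julia set of $f_{t_*}$.
\begin{enumerate}
\item If $\Psi(w_0)\in J$, then $x$ is active at $\tau_i(w_i)$ for some $w_i\to w_0$.
\item If $\Psi(w_0)\notin J$ and $t_*$ is robust, then for large $i$ the point $x$ is passive at $\tau_i(w)$ for all $w$ in a fixed neighborhood of $w_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the function $\Psi$ takes an escaping value and a repelling periodic value in each disc about $w_0$. By Hurwitz's theorem, $G_x\circ\tau_i$ has both positive values and zeros in that disc for large $i$. Part (2) follows from the normality just noted.
\end{proof}

\begin{lemma}\label{robust}
Robust parameters are dense in $\Sigma$.
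\end{lemma}

\begin{proof}
The other parameters lie in a countable union of points and of compact analytic arcs along which some cycle is indifferent. If the lemma fails, then by Baire's theorem a relatively open piece of $\Sigma$ lies in one such arc.

By Montel's theorem this piece contains a parameter $t'$ at which $a$ lands on a repelling periodic point. Let $L$ be the Poincar\'e function of that point. Suitable iterates of $a$, rescaled linearly about $t'$, converge to $L(w^e)$ for some $e\ge1$. By Lemma \ref{similarity}(1), the points $w$ for which $L(w^e)$ is in the Julia set lie on a line. So an open piece of the Julia set of $f_{t'}$ lies in a smooth curve, and hence the whole Julia set lies in a circle of the Riemann sphere \cite{ES}.

Such a polynomial is either conjugate to $z^d$, or has connected Fatou set and only real multipliers. In neither case is there an indifferent cycle, a contradiction.
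\end{proof}

\subsection{The parameter disc}\label{disc}
For Theorem \ref{main}, we start from a robust parameter in $\Sigma$. For Theorem \ref{wandering}, we start from a point of $\Sigma$ near $t_1$. We obtain a coordinate disc $U$ meeting $\Sigma$, on which $0$ is never periodic and one of the following holds for some $m$.
\begin{itemize}
\item[(I)] There is an open set $\cT\subset U\times\C$, forward invariant under $(t,z)\mapsto(t,f_t(z))$, which contains the graph of $f^m(0)$ and does not meet $U\times\{0\}$.
\item[(II)] $\beta=f^m(0)$ is a repelling periodic point throughout $U$.
\item[(III)] $\beta=f^m(0)$ is a parabolic periodic point throughout $U$, with a constant number of petals.
\end{itemize}
Case (I) covers escaping, attracted and Siegel targets. There $\cT$ is a small invariant neighborhood of $\infty$ or of the cycle.

We shrink $U$ finitely many times about points of $\Sigma$, so that every critical point $c$ satisfies the following.
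\begin{itemize}
\item[(U1)] Either $c$ is passive on $U$, or it is active at every point of $\Sigma\cap U$.
\item[(U2)] In case (I), either the graph over $U$ of some iterate of $c$ lies in $\cT$, or the orbit of $c(t)$ avoids $\cT$ for every $t\in\Sigma\cap U$.
\end{itemize}
We may assume that all of this holds on a larger disc containing $\overline U$. By (U1), either $G_c>0$ on $\overline U$, or $G_c=0$ on $\Sigma\cap U$.

Finally, we fix a robust $t_*\in\Sigma\cap U$. In cases (II) and (III) we avoid finitely many points, so that for some $q\ge1$,
\begin{equation}\label{unit}
f_t^m(z)-\beta(t)=z^q\cdot(\text{a unit})\quad\text{near }(t_*,0).
\end{equation}

From now on $C$ and $\kappa$ denote large and small positive constants that depend only on the data fixed so far. They may change from line to line. We let $\alpha$ be a H\"older exponent of $G$ on bounded sets over $\overline U$.

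\section{Critical recurrence along Galois orbits}\label{galois}

Put $\varrho(N)=\exp(-N^{0.96})$. Given $t_0\in U$ with $a_n(t_0)=0$, we write $z_l=a_l(t_0)$. For $k$ a power of $2$, an index $l<\min(k,n)$ is \emph{$k$-deep} for a critical point $c$ if
\[
|z_l-c(t_0)|<\exp(-k^{3/4}).
\]
The aim of this section is the following selection of conjugates.

\begin{proposition}\label{good}
There is a sequence of triples $(t_0,N_0,n)$, with $t_0\to t_*$, $N_0\to\infty$, $n\ge N_0^3$ and $\ord_{t_0}a_n\ge2$, such that the following hold for every critical point $c$ and every power of two $k\in[N_0,4n)$.
\begin{itemize}
\item[(G1)] $|z_l-c(t_0)|\ge\exp(-(l+N_0)^{1.005})$ for all $l<n$.
\item[(G2)] At most one index $l$ is $k$-deep for $c$, and it satisfies $N_0^2<l<\min(k,n)-\sqrt k$.
\item[(G3)] If an interval of integers $I\subset[0,\min(k,n))$ has no $k$-deep index, then
\[
\prod_{l\in I}|f_{t_0}'(z_l)|\ge d^{|I|}\exp(-Ck^{0.95}).
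\]
\item[(G4)] The function $a_{N_0}$ has an inverse branch on $\Delta(z_{N_0},2\varrho(N_0))$ which sends $z_{N_0}$ to $t_0$ and whose image has diameter at most $Cd^{-N_0/4}$.
\end{itemize}
\end{proposition}

\subsection{The beginning of the orbit}
We first use a count of inverse branches, in the manner of \cite{BrD,DGV}.

\begin{lemma}\label{initial}
For each large $N_0$ there is an open subset of $U$ on which \textup{(G4)} holds and
\begin{equation}\label{early}
|a_l-c|>\exp\bigl(-(l+N_0)^{1/2}\bigr)\quad\text{for all }l\le N_0^2\text{ and all critical }c .
\end{equation}
The $\mu_a$-measure of its complement in $U$ tends to $0$ as $N_0\to\infty$.
\end{lemma}

\begin{proof}
Fix a smooth metric on $\overline B$. Let $\psi$ be a critical point or a bounded constant, and let $\rho$ be small. Let $V\subset\overline B$ be a union of components of $\{|a_N-\psi|<8\rho\}$, on which $a_N-\psi$ has total degree $e$. We claim that
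\begin{equation}\label{mass}
\mu_a\bigl(U\cap V\cap\{|a_N-\psi|\le\rho\}\bigr)\le Cd^{-N}\bigl(\rho^\alpha e+\rho^{-2}\area V\bigr).
\end{equation}
Let $\chi\ge0$ be a smooth function equal to $1$ on the closed unit disc and supported in $\Delta(0,2)$. As $t'$ runs through a $\rho$-net of $U$, consider the test functions
\[
\chi\Bigl(\frac{t-t'}{\rho}\Bigr)\chi\Bigl(\frac{a_N-\psi}{\rho}\Bigr)\mathbf 1_V .
\]
Their Laplacians are bounded by $C\rho^{-2}(1+|(a_N-\psi)'|^2)$. If the support of one of them meets $\Sigma$, then H\"older continuity gives $G_a\le Cd^{-N}\rho^\alpha$ on that support. We integrate by parts, sum over $t'$, and use $\int_V|(a_N-\psi)'|^2=64\pi\rho^2e$. This proves \eqref{mass}.

We have $a_l\ne c$ by Lemma \ref{reduction}, and $\deg(a_l-c)\le Cd^l$. By \eqref{mass}, the set where the inequality \eqref{early} fails for a given large $l$ has measure at most $C(e^{-\alpha\sqrt l}+d^{-l}e^{2\sqrt l})$, which is summable in $l$. For each fixed $l$ this measure tends to $0$ as $N_0\to\infty$, since $\mu_a$ has no atoms. Dominated convergence now takes care of \eqref{early}.

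For (G4), put $N=N_0$ and $\rho=\varrho(N)$. Let $\zeta$ run through a $\rho$-net of a disc containing the filled Julia sets over $U$, so that the discs $\Delta(\zeta,8\rho)$ have bounded overlap. Call a component of $a_N^{-1}(\Delta(\zeta,8\rho))$ \emph{bad} if its degree is at least $2$ or its area exceeds $d^{-N/2}$.

A component of degree $e$ contains at least $e-1$ critical points of $a_N$, and there are at most $Cd^N$ of these. So the bad components have total degree at most $Cd^N$, and their total area is at most $C$. By \eqref{mass} they account for measure at most $C(\rho^\alpha+d^{-N}\rho^{-2})$, which tends to $0$. For any other component, the inverse branch maps $\Delta(\zeta,4\rho)$ to a set of diameter at most $Cd^{-N/4}$, by the area--diameter inequality \cite{BrD}.
\end{proof}

\subsection{The rest of the orbit}
For an interval of integers $I\subset[0,\min(k,n))$, put
\[
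\cE(I)=-\sum_{i,j\in I,\ i\ne j}\log|z_i-z_j|,\qquad E=k^{1.12}.
\]
The points $z_0,\dots,z_n$ are distinct, because $0$ is not periodic over $U$. The same holds at every conjugate of $t_0$. The next lemma follows Baker's argument in \cite{Ba}.

\begin{lemma}\label{energy}
Let $t$ be far enough along the sequence of Lemma \ref{reduction}. The proportion of its conjugates at which $\cE(I)>E$ is at most $Ck^{-0.12}\log k$.
\end{lemma}

\begin{proof}
By Theorem \ref{equi}, $t$ has a conjugate in $U$. For a place $v$ of $F(t)$, let $\cE_v(I)$ and $G_v$ be the $v$-adic energy and escape rate at $t$. We have $\log|z|_v\le G_v(z)+\lambda_v$, where $\lambda_v\ge0$, $\lambda_v\ge1$ for archimedean $v$, and $\sum_vn_v\lambda_v\le C$. Here $n_v$ are the usual normalized weights, and the last bound comes from \eqref{heights}.

If $e=\sum e_sd^s$ in base $d$, then $P_e=\prod_s(f_t^s)^{e_s}$ is monic of degree $e$. For $e<k$ it satisfies $\log|P_e(z)|_v\le kG_v(z)+C\lambda_v\log k$. Writing the Vandermonde determinant as $\det(P_e(z_i))$, we get $\cE_v(I)\ge-R_v$, where
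\[
R_v=2k\sum_{i\in I}G_v(z_i)+C\lambda_vk\log k .
\]
The product formula gives $\sum n_v\cE_v(I)=0$, and \eqref{heights} gives $\sum n_vR_v\le Ck\log k$. Now apply Markov's inequality to the nonnegative numbers $\cE_v(I)+R_v$.
\end{proof}

To use this bound we regularize point masses, as in \cite{FRL}.

\begin{lemma}\label{discrepancy}
Let $k$ be large and put $\eta=k^{-1/\alpha}$. If $t_0\in U$ and $\cE(I)\le E$, then
\begin{align}
\sum_{i,j\in I,\ i\ne j}\log^+\frac{12\eta}{|z_i-z_j|}&\le2E,\label{pairs}\\
\sum_{i\in I}\log\max\bigl(|z_i-c(t_0)|,\exp(-k^{3/4})\bigr)&\ge-Ck^{0.95}\label{birkhoff}
\end{align}
for every critical point $c$.
\end{lemma}

\begin{proof}
We suppress $t_0$ from the notation. The pairing
\[
\langle\nu,\nu'\rangle=-\iint\log|z-w|\,d\nu(z)\,d\nu'(w)
\]
is positive semidefinite on compactly supported signed measures of mass zero with continuous potentials. Let $\omega$ be the equilibrium measure of $f$. Its potential is $G$, since $f$ is monic.

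Let $\sigma_i$ be the uniform probability measure on the circle of radius $r\in\{\eta,12\eta\}$ about $z_i$, and put $\sigma=\sum_{i\in I}\sigma_i$. Then $\langle\sigma_i,\sigma_j\rangle\le-\log\max(|z_i-z_j|,r)$. Also $\int G\,d\sigma\le C$, by H\"older continuity and because $G(z_i)\le Cd^{\,i-n}$. Therefore
\[
0\le\bigl\|\sigma-|I|\omega\bigr\|^2\le\cE(I)+Ck\log k-\sum_{i\ne j}\log^+\frac r{|z_i-z_j|}.
\]
This proves \eqref{pairs}, and shows that $\|\sigma-|I|\omega\|^2\le2E$.

Now take $r=\eta$, and let $\sigma_c$ be the corresponding measure about $c$. We have $\|\sigma_c-\omega\|^2\le C\log k$. Since $G\ge0$,
\[
\langle\sigma,\sigma_c\rangle\le\langle\sigma-|I|\omega,\sigma_c-\omega\rangle\le C(E\log k)^{1/2}.
\]
The term $\langle\sigma_i,\sigma_c\rangle$ equals $-\log|z_i-c|$ if $|z_i-c|\ge2\eta$, and is positive otherwise. So the points outside $\Delta(c,2\eta)$ contribute at least $-C(E\log k)^{1/2}$ to \eqref{birkhoff}.

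Let $r_1\le r_2\le\cdots$ be the distances from $c$ to the other points. By \eqref{pairs} we have $j(j-1)\log(6\eta/r_j)\le2E$. As $\log(6\eta/r_j)>1$, this gives $\log(1/r_j)\le CEj^{-2}\log k$ for $j\ge2$. These points thus contribute at least
\[
-\sum_{j\ge1}\min\bigl(k^{3/4},CEj^{-2}\log k\bigr)\ge-C\bigl(k^{3/4}E\log k\bigr)^{1/2}\ge-Ck^{0.95}.\qedhere
\]
\end{proof}

\noindent\emph{Proof of Proposition \ref{good}:}
Fix a disc $U'\subset U$ about $t_*$, so that $\mu_a(U')>0$. Let $t$ be far along the sequence of Lemma \ref{reduction}. For $l<n$, the number $a_l(t)-c(t)$ is nonzero and has bounded height. So the proportion of conjugates at which its modulus is below $e^{-T}$ is at most $C/T$. We discard the following conjugates.
\begin{itemize}
\item Those at which (G1) fails. Their proportion is $O(N_0^{-0.005})$.
\item For each $k$, those with a $k$-deep index $l\ge\min(k,n)-\sqrt k$. Their proportion is $O(k^{-1/4})$.
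\item For each $k$, cut $[0,\min(k,n))$ into $O(k^{0.05})$ blocks of length at most $k^{0.95}$. Discard the conjugates at which $\cE(I)>E$ for some union $I$ of consecutive blocks. By Lemma \ref{energy}, their proportion is $O(k^{-0.02}\log k)$.
\end{itemize}
After summing over the powers of two $k\ge N_0$, the total proportion tends to $0$ as $N_0\to\infty$, uniformly in $n$. Take $N_0$ large and then $n$ large. By Theorem \ref{equi}, some remaining conjugate $t_0$ lies in $U'$ and in the open set of Lemma \ref{initial}. It satisfies (G1) and (G4).

The bound $l>N_0^2$ in (G2) follows from \eqref{early}, since $(l+N_0)^{1/2}<k^{3/4}$ for $l<k$. If $l<l'$ were both $k$-deep for $c$, then
\[
|z_{l+i}-z_{l'+i}|\le2C^i\exp(-k^{3/4})\qquad(0\le i<\sqrt k).
\]
These pairs would contribute at least $k^{5/4}/2>2E$ to \eqref{pairs} for $I=[0,\min(k,n))$. This proves (G2).

For (G3), enlarge $I$ to a union of blocks. This adds at most $2k^{0.95}$ terms to the sum in \eqref{birkhoff}, each at most $C$. So \eqref{birkhoff} holds for $I$ itself. We conclude from $|f_{t_0}'(z)|=d\prod_c|z-c(t_0)|$, where the product is taken with multiplicities. Finally, let $U'$ shrink to $t_*$. \qed

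\section{Degrees in parameter and phase space}\label{degrees}

We work with the triples of Proposition \ref{good}, and omit finitely many of them whenever convenient. Thus $N_0$ is as large as we like, while all constants are independent of the triple. Put
\[
D=d^{d-1},\qquad\kappa_0=\frac{\log d}{5D^2}.
\]
For $N_0\le N\le n$, let $k(N)$ be the power of two in $[2N,4N)$. By (G2) there are at most $d-1$ indices that are $k(N)$-deep.

\subsection{Pulling back discs}

\begin{lemma}\label{pullback}
Let $0\le l\le N$ and $0\le\rho,r\le2\varrho(N)$. Let $\cS\subset\{|t-t_0|\le r\}\times\C$ be a connected set containing $(t_0,z_l)$, on which $|f_t^{N-l}(z)-z_N|\le\rho$. Then on $\cS$,
\[
|z-z_l|\le\exp(CN^{0.95})\bigl(d^{\,l-N}\rho+r\bigr)^{1/D}.
\]
If $[l,N)$ has no $k(N)$-deep index, the same holds with $1$ in place of $1/D$.
\end{lemma}

\begin{proof}
Put $k=k(N)$. We find bounds $s_i$ for $|f_t^{i-l}(z)-z_i|$ on $\cS$ by descending induction, starting with $s_N=\rho$. The points $f_t^{i-l}(z)$ form a connected set containing $z_i$, and $f_{t_0}$ maps this set to within $s_{i+1}+Cr$ of $z_{i+1}$. As $f_{t_0}$ is monic, we can always take $s_i=2d(s_{i+1}+Cr)^{1/d}$. We do so if $i$ is deep.

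If $i$ is not deep, then $|f_{t_0}'/f_{t_0}'(z_i)-1|\le1/k$ on the disc about $z_i$ of radius $k^{-2}\exp(-k^{3/4})$. Provided that $s_{i+1}+Cr\le\exp(-k^{0.8})$, connectedness allows us to take
\[
s_i=\frac{s_{i+1}+Cr}{(1-1/k)\,|f_{t_0}'(z_i)|}.
\]
By (G3), a stretch $[i,i')$ without deep indices then gives $s_i\le\exp(Ck^{0.95})(d^{\,i-i'}s_{i'}+r)$. Combining at most $d$ stretches and $d-1$ deep steps yields the stated bound, at $l$ and at every intermediate index. That bound is at most $\exp(-\kappa N^{0.96})$, so the proviso holds throughout.
\end{proof}

\begin{definition}
A pair $(c,j)$ is \emph{$N$-relevant} if $N^{0.99}\le j<N$ and $j$ is $k(N)$-deep for $c$. The function $y(t)=f_t^{N-j}(c(t))$ is then an \emph{$N$-relevant value}.
\end{definition}

There are at most $d-1$ such values. For a relevant pair, (G2) gives $j<n-\sqrt{k(N)}$. So $G(t_0,z_j)$ and hence $G_c(t_0)$ tend to $0$ as $N_0\to\infty$, and by \S\ref{disc},
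\begin{equation}\label{vanish}
G_c=0\quad\text{on }\Sigma\cap U .
\end{equation}
In case (I), the first alternative of (U2) would put a bounded iterate of $z_j$ in $\cT$, and therefore also $z_n=0$. So
\begin{equation}\label{notrap}
\text{the orbit of $c(t)$ avoids $\cT$ for all }t\in\Sigma\cap U .
\end{equation}

\begin{lemma}\label{critical}
In Lemma \ref{pullback}, let $l=0$ and $r\le e^{-\kappa_0N/2}$. If $f_t^j(z)=c(t)$ for some $(t,z)\in\cS$ and $j<N$, then $(c,j)$ is $N$-relevant.
\end{lemma}

\begin{proof}
Apply Lemma \ref{pullback} to the $j$-th image of $\cS$. It gives $|z_j-c(t_0)|\le\exp(-\kappa N^{0.96})$, so $j$ is $k(N)$-deep and $j>N_0^2$. If $j\le N/2$, it gives $|z_j-c(t_0)|\le e^{-\kappa N}$. Then (G1) shows that $(2j)^{1.005}\ge\kappa N$, so $j\ge N^{0.99}$.
\end{proof}

\subsection{Comparing degrees}
For $0<\rho\le\varrho(N)$, let $V(N,\rho)$ be the component of $a_N^{-1}(\Delta(z_N,\rho))$ containing $t_0$. Let $W(N,\rho)$ be the component of $f_{t_0}^{-N}(\Delta(z_N,\rho))$ containing $z_0$. Put
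\[
\theta(N,\rho)=\frac{\deg\bigl(a_N|V(N,\rho)\bigr)}{\deg\bigl(f_{t_0}^N|W(N,\rho)\bigr)}.
\]
By Lemma \ref{critical}, the denominator is at most $D$. By (G1), for all small enough $\rho$,
\begin{equation}\label{goal}
\theta(n,\rho)=\ord_{t_0}a_n\ge2 .
\end{equation}
We say that $(N,\rho)$ is \emph{clear over} a set $V$ if $|y-z_N|\ne\rho$ on $\overline V$ for every $N$-relevant value $y$.

\begin{lemma}\label{transfer}
Let $N\le N'\le\min(2N,n)$ and $V=V(N,\rho)$. Suppose that $\diam V\le e^{-\kappa_0N}$, and that $(N,\rho)$ and $(N',\rho')$ are clear over $V$. Let $\cW'$ be the component containing $(t_0,z_0)$ of
\[
\{(t,z)\in V\times\C:|f_t^{N'}(z)-z_{N'}|<\rho'\}.
\]
If $|f_t^N(z)-z_N|\le\rho/2$ on $\cW'$, then $V(N',\rho')\subset V$ and $\theta(N',\rho')\le\theta(N,\rho)$.
\end{lemma}

\begin{proof}
Put $V'=V(N',\rho')$. Over the component of $V\cap V'$ containing $t_0$, the graph of $a$ lies in $\cW'$. So this component is relatively compact in $V$, and must equal $V'$.

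Define $\cW$ in the same way as $\cW'$, using $(N,\rho)$. It contains $\cW'$ and the graph of $a$ over $V$. Each fiber $\cW_t$ is a union of components of $f_t^{-N}(\Delta(z_N,\rho))$. By Lemma \ref{critical} and clearness, the critical values of $f_t^N$ on $\overline{\cW_t}$ stay a definite distance from the boundary circle. Hence these components vary continuously without merging, and form a finite connected covering of $V$. By the maximum principle $V$ is simply connected, so each $\cW_t$ is connected. For a small $\varepsilon>0$ independent of $t$, the set
\[
Q_t=\{z\in\cW_t:|f_t^N(z)-z_N|\le(1-\varepsilon)\rho\}
\]
is then a closed Jordan disc containing $\cW'_t$. In the same way each $\cW'_t$ is connected.

Let $P(t,z)$ be the monic polynomial in $z$ whose roots are the solutions of $f_t^N(z)=z_N$ in $\cW_t$, with multiplicities. Define $\widetilde P$ similarly from $\cW'$ and $N'$. Both are holomorphic in $t\in V$. Their degrees $e$ and $\tilde e$ are the denominators of $\theta(N,\rho)$ and $\theta(N',\rho')$. The function $P(t,a(t))$ has exactly $\deg(a_N|V)$ zeros in $V$, and $\widetilde P(t,a(t))$ has at least $\deg(a_{N'}|V')$.

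All roots of both polynomials lie in $Q_t$. So on $\C\setminus Q_t$ the quotient $\widetilde P^{\,e}/P^{\tilde e}$ has a unique logarithm that vanishes at infinity, and this logarithm is continuous in $(t,z)$. For $t$ near $\partial V$ we have $a(t)\notin Q_t$. By the argument principle, $\widetilde P(t,a(t))^e$ and $P(t,a(t))^{\tilde e}$ have equally many zeros in $V$. The inequality follows.
\end{proof}

\subsection{Slow motion of the critical values}
Choose integers $N_0<N_1<\dots<N_s=n$ whose gaps $M_i=N_{i+1}-N_i$ satisfy
\[
N_i^{0.98}\le M_i\le3N_i^{0.98}.
\]

\begin{proposition}\label{nest}
There are radii $\rho_i\in[\varrho(N_i)/2,\varrho(N_i)]$ such that the sets $V_i=V(N_i,\rho_i)$, $0\le i\le s$, are nested topological discs with the following properties.
\begin{enumerate}
\item $\theta(N_i,\rho_i)\le1$, and $(N_i,\rho_i)$ is clear over $V_i$.
\item $\diam V_i\le e^{-\kappa_0N_i}$. For $l<i$, a Riemann map $\varphi_l:(V_l,t_0)\to(\Delta(0,1),0)$ satisfies $|\varphi_l|\le e^{-\kappa_0(N_i-N_l)}$ on $V_i$.
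\item If $N$ is one of $N_i,N_{i+1},N_{i+2}$ and $y$ is an $N$-relevant value, then $\diam y(V_i)\le\exp(-\kappa N^{0.99})$.
\end{enumerate}
\end{proposition}

We record three estimates for the proof. The first is that, for $N_0\le N\le n-N^{0.98}$,
\begin{equation}\label{lower}
\max_{|z-z_N|\le\varrho(N)/4}G(t_0,z)\ge\exp(-C_1N^{0.96})
\end{equation}
with a constant $C_1$. Indeed, let $M=\lceil8DN^{0.96}\rceil$, and suppose that $G(t_0,\cdot)\le d^{-M}$ on this disc. Then $|f_{t_0}^M|\le C$ there. By the Schwarz lemma, $f_{t_0}^M$ maps $\Delta(z_N,\varrho(N)^4)$ into $\Delta(z_{N+M},\varrho(N+M))$. Lemma \ref{pullback} then gives $\varrho(N)^4\le\exp(CN^{0.95})d^{-M/D}$, which is false.

Second, let $u,v\ge0$ be bounded continuous subharmonic functions on $\Delta(z,\rho)$ with $uv=0$. Then for $r\le\rho/4$,
\begin{equation}\label{carleman}
\sup_{\Delta(z,r)}u\cdot\sup_{\Delta(z,r)}v\le C(r/\rho)^2\,\sup u\cdot\sup v .
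\end{equation}
To see this, suppose that the left side is positive. Then each circle of radius $\tau\in(r,\rho)$ meets $\{u>0\}$ and $\{v>0\}$ in disjoint nonempty sets, of angular measures $\vartheta_u(\tau)$ and $\vartheta_v(\tau)$. The Carleman--Tsuji inequality \cite[Theorem III.67]{Ts} gives
\[
\sup_{\Delta(z,r)}u\le C\exp\Bigl(-\pi\int_{2r}^{\rho/2}\frac{d\tau}{\tau\vartheta_u(\tau)}\Bigr)\sup u,
\]
and likewise for $v$. We multiply these and use $1/\vartheta_u+1/\vartheta_v\ge2/\pi$.

Third, let $\mathcal B$ be a Blaschke product with at most $D$ zeros $w_\nu$. If $S\subset\Delta(0,1)$ is connected, contains $0$, and has $\sup_S|w|=r$, then
\begin{equation}\label{blaschke}
\sup_S|\mathcal B|\ge\kappa\prod_\nu\max(r,|w_\nu|)\ge\kappa r^D .
\end{equation}
This is seen by evaluating at a point of $S$ whose modulus is at least $r/2$ and differs from every $|w_\nu|$ by at least $r/(5D)$.

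\begin{lemma}\label{box}
Suppose that $V_0,\dots,V_i$ satisfy \textup{(1)} and \textup{(2)} of Proposition \ref{nest}. Let $c$ be a critical point satisfying \eqref{vanish}. Then for $l<i$,
\[
\sup_{V_l}G_c\le d^{N_0-N_l}\exp(CN_l^{0.98}).
\]
\end{lemma}

\begin{proof}
For every $A\ge0$, the function $(G_c-AG_a)^+$ is subharmonic on $U$. Indeed, $G_a$ is harmonic off $\Sigma$, and the function is nonnegative and vanishes on $\Sigma$. Put
\[
\eta_l=\tfrac13d^{-M_l}\exp(-C_1N_{l+1}^{0.96}).
\]
Starting from $A_0=0$, define
\[
u_l=(G_c-A_lG_a)^+,\qquad S_l=\sup_{V_l}u_l,\qquad A_{l+1}=A_l+d^{N_l}S_l/\eta_l .
\]
On $V_l$ we have $u_{l+1}\le S_l$, and $u_{l+1}(t)=0$ whenever $G(t,a_{N_l}(t))\ge\eta_l$. In particular $S_{l+1}\le S_l$.

Suppose that $l+1<i$ and that $[N_l,N_{l+1})$ has no $k(N_{l+1})$-deep index. On $\Delta(z_{N_l},\rho_l)$ consider the subharmonic functions
\[
u(\zeta)=\max\{u_{l+1}(t):t\in V_l,\ a_{N_l}(t)=\zeta\},\qquad v(\zeta)=(G(t_0,\zeta)-2\eta_l)^+ .
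\]
For $t\in V_l$ we have $|G(t,\zeta)-G(t_0,\zeta)|\le Ce^{-\alpha\kappa_0N_l}\le\eta_l$. Hence $uv=0$.

Let $r=\exp(CN_l^{0.95})d^{-M_l}\rho_l$. By Lemma \ref{pullback}, the disc $\Delta(z_{N_l},r)$ contains $a_{N_l}(V_{l+1})$. It also contains the component of $f_{t_0}^{-M_l}(\Delta(z_{N_{l+1}},\rho_{l+1}))$ through $z_{N_l}$. By \eqref{lower}, that component has a point at which $v\ge\eta_l$. So \eqref{carleman} gives $S_{l+1}\eta_l\le C(r/\rho_l)^2S_l$, and therefore
\[
S_{l+1}\le S_l\,d^{-M_l}\exp(CN_l^{0.96}).
\]

For each value of $k(N_{l+1})$, at most $d-1$ of the intervals contain a deep index. So the excluded intervals below $N_l$ have total length $O(N_l^{0.98})$. Also $\sum_{l'<l}N_{l'}^{0.96}=O(N_l^{0.98})$. As $S_0\le C$, we obtain
\[
S_l\le d^{N_0-N_l}\exp(CN_l^{0.98}),\qquad\text{and then}\qquad A_l\le d^{N_0}\exp(CN_l^{0.98}).
\]
On $V_l$ we have $G_c\le A_lG_a+S_l$ and $G_a\le Cd^{-N_l}$. The lemma follows.
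\end{proof}

\noindent\emph{Proof of Proposition \ref{nest}:}
For $i=0$ take $\rho_0=\varrho(N_0)$. There are no $N_0$-relevant pairs, so (1) and (2) follow from (G4). Assume that (1) and (2) hold up to $i$.

We first prove (3) for $i$. Let $(c,j)$ be $N$-relevant, and let $l$ be the largest index with $N_l\le N-j/2$. Since $j\ge N^{0.99}$, we have $l<i$ and $N_i-N_l\ge j/3$. By Lemma \ref{box}, for $t\in V_l$,
\[
G(t,y(t))=d^{N-j}G_c(t)\le d^{N_0-j/2}\exp(CN^{0.98})\le1,
\]
where we also used $j>N_0^2$. So $|y|\le C$ on $V_l$. The Schwarz lemma and (2) give $\diam y(V_i)\le Ce^{-\kappa_0j/3}$, which proves (3).

Now let $i<s$. By (3), each of the at most $d-1$ values that are $N_{i+1}$-relevant varies on $V_i$ by much less than $\varrho(N_{i+1})$. So we can choose $\rho_{i+1}$ such that $(N_{i+1},\rho_{i+1})$ is clear over $V_i$. On the corresponding set $\cW'$, Lemma \ref{pullback} gives
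\[
|f_t^{N_i}(z)-z_{N_i}|\le\rho_i\,d^{-M_i/(2D)} .
\]
Lemma \ref{transfer} now shows that $V_{i+1}\subset V_i$ and that (1) holds for $i+1$.

By (1) for $i$, we can write $a_{N_i}-z_{N_i}=\rho_i\,\mathcal B\circ\varphi_i$ with a Blaschke product $\mathcal B$ of degree at most $D$. The last display and \eqref{blaschke} give
\[
|\varphi_i|\le Cd^{-M_i/(2D^2)}\le e^{-\kappa_0M_i}\quad\text{on }V_{i+1}.
\]
Together with the Schwarz lemma and (G4), this proves (2) for $i+1$. \qed

\section{Transversality at the target}\label{target}

It remains to continue the nest at time $n$, with radii tending to zero. Recall that $z_n=0$.

\begin{proposition}\label{last}
Let $\varepsilon=1/(20d)$. For all but finitely many triples, every $n$-relevant value $y$ satisfies
\[
\diam y(V(n,\rho))\le\varepsilon\max(\rho,|y(t_0)|)\qquad\text{for all }0<\rho\le\rho_s .
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails for some $y$ and $\rho$ in infinitely many triples. We pass to subsequences freely, and assume that $y$ always comes from the same critical point $c$. By Proposition \ref{nest}(3),
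\begin{equation}\label{tiny}
\rho+\sup_{V_{s-2}}|y|\le\exp(-\kappa n^{0.99}).
\end{equation}

\smallskip\noindent\emph{Case \textup{(I)}.}
By \eqref{tiny}, the orbit of $c(t)$ enters $\cT$ for every $t\in V_{s-2}$. By \eqref{notrap}, the disc $V_{s-2}$ misses $\Sigma$, so $G_a$ is harmonic on it. Harnack's inequality gives
\[
\sup_{V_{s-1}}G_a\le CG_a(t_0)\le Cd^{-n}.
\]
On the other hand, by \eqref{lower} and H\"older continuity, this supremum is at least $\frac12d^{-N_{s-1}}\exp(-C_1n^{0.96})$. As $n-N_{s-1}\ge N_{s-1}^{0.98}$, this is a contradiction.

\smallskip\noindent\emph{A rescaling for cases \textup{(II)} and \textup{(III)}.}
We use the coordinate $w=\varphi_s$ on $V_s$. Write $a_n=\rho_s\mathcal B(w)$, where $\mathcal B$ has at most $D$ zeros $w_\nu$, and write $y=\sum_jy_jw^j$. Put
\[
X(r)=\rho_s\prod_\nu\max(r,|w_\nu|),\qquad Y(r)=\max_{j\ge0}|y_j|r^j .
\]
Both $\log X$ and $\log Y$ are convex piecewise linear functions of $\log r$ with integer slopes. The slopes of $\log X$ are at most $D$.

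Let $r$ be the supremum of $|w|$ on $V(n,\rho)$. By \eqref{blaschke} we have $X(r)\le C\rho$, so $r\to0$ by \eqref{tiny}. Moreover
\[
\varepsilon\max(\rho,|y_0|)<\diam y(V(n,\rho))\le2\max_{j\ge1}|y_j|(2r)^j .
\]
With $r_1=4r/\varepsilon$ we get $\max_{j\ge1}|y_j|r_1^j>\max(\rho,|y_0|)$. Thus $Y(r_1)\ge\kappa X(r_1)$, and the slopes of $\log Y$ are at least $1$ beyond $r_1$.

By \eqref{tiny}, the ratio $Y/X$ is smaller than $e^{-\sqrt n}$ at radius $1/2$. Let $r_2\in(r_1,1/2)$ be the first radius at which it equals $e^{-\sqrt n}$. Then $\log(Y/X)$ has negative slope on a subset of $[\log r_1,\log r_2]$ of length at least $\kappa\sqrt n$. At most $D^2$ pairs of slopes occur on this subset, each on an interval. So on some interval of length at least $\kappa\sqrt n$, the slopes of $\log X$ and $\log Y$ are constants $e$ and $e'$ with
\[
1\le e'<e\le D .
\]

Let $\log r_0$ be the midpoint of this interval, and put $\tau(w)=\varphi_s^{-1}(r_0w)$. The maps $\tau$ are defined on discs which exhaust $\C$, and they converge to $t_*$. There are nonzero numbers $\xi,\xi'\to0$ such that
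\begin{equation}\label{monomials}
\xi^{-1}\,a_n\circ\tau\to w^e,\qquad \xi'^{-1}\,y\circ\tau\to w^{e'}
\end{equation}
locally uniformly on $\C$. Here $|\xi|$ is comparable to $X(r_0)$, and $|\xi'|=Y(r_0)\ge e^{-\sqrt n}X(r_0)$. Hence
\begin{equation}\label{drift}
\log\frac1{|\xi\xi'|}\le C\Bigl(n+\log\frac1{r_0}\Bigr),\qquad|\tau(w)-t_0|\le r_0|w|e^{-\kappa_0n}.
\end{equation}

\smallskip\noindent\emph{Case \textup{(II)}.}
Let $\beta$ have period $p$ and multiplier $\lambda(t)$. Let $L_t$ be its normalized Poincar\'e function, so that $f_t^p(L_t(\zeta))=L_t(\lambda(t)\zeta)$, and put $L=L_{t_*}$. Choose $l$ with $1\le|\lambda(t_0)^l\xi^q|\le|\lambda(t_0)|$. By \eqref{drift} we have $\lambda(\tau(w))^l/\lambda(t_0)^l\to1$. So by \eqref{unit} and \eqref{monomials},
\[
a_{n+m+pl}\circ\tau\to L(\gamma w^{qe})
\]
for some $\gamma\ne0$. In the same way, suitable iterates of $c$, composed with $\tau$, converge to $L(\gamma'w^{qe'})$ with $\gamma'\ne0$.

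By Lemma \ref{similarity}(1), $c$ is active somewhere in $U$. By (U1) it is then active at every point of $\Sigma\cap U$. Let $J$ be the Julia set of $f_{t_*}$. Applying part (1) of that lemma to $a$ and part (2) to $c$, we find that
\[
L(\gamma w^{qe})\in J\ \Longrightarrow\ L(\gamma'w^{qe'})\in J .
\]

The set $\cJ=\{\zeta\in\C:L(\exp\zeta)\in J\}$ is closed, nonempty and different from $\C$. It is invariant under the lattice $\Lambda=2\pi i\Z+(\log\lambda(t_*))\Z$. The implication above says that an affine map with derivative $e'/e<1$ sends $\cJ$ into itself. So $\cJ$ contains a translate of $(e'/e)^j\Lambda$ for every $j$. Then $\cJ$ is dense, a contradiction.

\smallskip\noindent\emph{Case \textup{(III)}.}
For some $p$ and $\nu\ge1$ we have
\[
f_t^p(\beta+z)=\beta+z+A(t)z^{\nu+1}+\cdots,\qquad A(t_*)\ne0 .
\]
Let $\mathcal R=\{z:A(t_*)z^\nu>0\}$ be the union of the repelling directions. By \eqref{unit} and \eqref{monomials}, there are $\gamma,\gamma'\ne0$ with
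\[
|\xi|^{-q}(a_{n+m}-\beta)\circ\tau\to\gamma w^{qe},\qquad|\xi'|^{-q}(f^m(y)-\beta)\circ\tau\to\gamma'w^{qe'} .
\]

Suppose that $\gamma w_0^{qe}\in\mathcal R$. Let $\Phi_t$ be a Fatou coordinate on the corresponding repelling petal, depending holomorphically on $t$. It satisfies $\Phi_t(\beta+z)\sim-1/(\nu A(t)z^\nu)$, and its inverse extends to an entire function $\Psi_t$ with $\Psi_t(\zeta+1)=f_t^p(\Psi_t(\zeta))$. Near $w_0$, the functions
\[
|\xi|^{q\nu}\,\Phi_{\tau(w)}\bigl(a_{n+m}(\tau(w))\bigr)
\]
converge to a non-constant function whose value at $w_0$ is real and negative.

Fix $\zeta\in\C$. By Hurwitz's theorem there are integers $l\to\infty$ and points $w\to w_0$ with $\Phi_{\tau(w)}(a_{n+m}(\tau(w)))=\zeta-l$. At these points $a_{n+m+pl}(\tau(w))=\Psi_{\tau(w)}(\zeta)$. We can choose $\zeta$ so that $\Psi_{t_*}(\zeta)$ escapes, and also so that it lies in an attracting petal. Hence $\tau(w)\in\Sigma$ for some $w\to w_0$.

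The same argument shows that $c$ is active somewhere in $U$, and hence on all of $\Sigma\cap U$. If $\gamma'w_0^{qe'}\notin\mathcal R$, then $f^m(y)(\tau(w))$ eventually lies in an attracting petal for all $w$ in a fixed neighborhood of $w_0$. Then $c$ is passive at all these parameters, which is impossible. We conclude that
\[
\gamma w^{qe}\in\mathcal R\ \Longrightarrow\ \gamma'w^{qe'}\in\mathcal R .
\]
The condition on the left defines $qe\nu$ rays, and the one on the right only $qe'\nu$. This contradiction completes the proof.
\end{proof}

\noindent\emph{Proof of Theorems \ref{main} and \ref{wandering}:}
If either theorem fails, we obtain the triples of Proposition \ref{good}. Take one for which Propositions \ref{nest} and \ref{last} hold.

Suppose that $\rho\le\rho_s$, that $\theta(n,\rho)\le1$, and that $(n,\rho)$ is clear over $V(n,\rho)$. This is true for $\rho=\rho_s$. Let $y$ be an $n$-relevant value. If $|y(t_0)|\ge\rho$, then $|y|>\rho/2$ on the closure of $V(n,\rho)$. Otherwise $|y|$ ranges there over an interval of length at most $\varepsilon\rho$. As there are at most $d-1$ such values, we can choose $\rho'\in[\rho/4,\rho/2]$ with $(n,\rho')$ clear over $V(n,\rho)$. Lemma \ref{transfer}, with $N=N'=n$, gives $\theta(n,\rho')\le1$.

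Repeating this step, we find arbitrarily small $\rho$ with $\theta(n,\rho)\le1$. This contradicts \eqref{goal}. \qed

\medskip

\noindent\emph{Proof of Corollary \ref{integral}:}
By Theorem \ref{main}, $b$ is not preperiodic. Fix any embedding $\Qbar\subset\C$. Since $\deg a_n\to\infty$, the set $\{G_a=0\}$ is compact in $\C$. By Theorem \ref{wandering}, $G_b$ vanishes on its boundary. By the maximum principle, $G_b$ vanishes on the whole set.

If $a(t)$ is preperiodic, then $t$ is a root of a monic polynomial $a_n-a_l$, so it is an algebraic integer. The orbit of $b(t)$ thus consists of algebraic integers in one number field. We have just seen that this orbit is bounded under every complex embedding. It is therefore finite. \qed

\end{document}
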